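\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sn}[1]{[\![#1]\!]_T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{White noise solutions of SQG and non-uniqueness for mSQG equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
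\maketitle

\begin{abstract}
Stationary solutions with white noise marginal are constructed for the inviscid Surface Quasi-Geostrophic equation (SQG) and for its more singular variants. Previous constructions needed a smoothing of order $\epsilon>0$ in the velocity (mSQG). For these equations, and also for mSQG with small $\epsilon>0$, white noise solutions are shown not to be unique in law: almost every initial condition is the starting point of infinitely many trajectories.
\end{abstract}

\section{Introduction}

On the torus $\T^2=\R^2/\Z^2$ we study the active scalar equations
\begin{equation}\label{eq:msqg}
\begin{split}
&\partial_t\theta+u\cdot\nabla\theta=0,\\
&u=\nabla^\perp\Lambda^{-1-\epsilon}\theta,
\end{split}
\end{equation}
with $\Lambda=(-\Delta)^{1/2}$ and $\epsilon\in(-1,1)$. The value $\epsilon=0$ gives SQG, a model for the surface temperature of a rotating stratified fluid, known for its analogies with the 3D Euler equations \cite{CMT}. The values $\epsilon\in(0,1)$ give the mSQG equations, which lie between SQG and the 2D Euler equations ($\epsilon=1$). The flow formally preserves volume and the $L^2$-norm, hence also the law $\mu$ of white noise, a Gaussian measure on $H^{-1-}=\bigcap_{\delta>0}H^{-1-\delta}(\T^2)$. The results closest to ours are the following.

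\begin{itemize}
\item[1.] For $\epsilon=1$, solutions with law $\mu$ at every time were obtained by Albeverio and Cruzeiro \cite{AC} from Galerkin approximations and by Flandoli \cite{F} from point vortices.
\item[2.] For $\epsilon\in(0,1)$, the two constructions were carried out by Nahmod, Pavlovi\'c, Staffilani and Totz \cite{NPST} and by Flandoli and Saal \cite{FS}, respectively. The main theorem of \cite{FS} gives a stationary solution with continuous paths in $H^{-1-}$. It has been extended to equations with transport noise \cite{LZ} and to the plane \cite{Liang}.
\item[3.] These constructions stop short of SQG, where the variance of each Fourier mode of the nonlinearity diverges logarithmically; see \cite{NPST,FS,Liang}. Uniqueness is left open in \cite{NPST,FS}. For the related question of essential skew-adjointness of the Liouville operator in the Euler case, see \cite{AF,GrP}.
\item[4.] Convex integration gives non-unique weak solutions of SQG \cite{BSV,BJN}, and non-Gaussian stationary solutions of randomly forced SQG \cite{HLZZ}. These results do not concern the measure $\mu$.
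\end{itemize}

Our first result extends the existence theorem of \cite{FS} from $(0,1)$ to the whole range $(-1,1)$. The nonlinear term is defined by mollifying, integrating in time and then removing the mollifier (Definition \ref{def:sol}). For $\epsilon>0$ this is the notion of solution of \cite{FS}. Let $\pi_N$ be the projection on the Fourier modes $|k|\le N$, let $E_N$ be its range and $\mu_N$ the image of $\mu$. A process is called \emph{admissible of order $N$} if it is stationary, has $C^\infty$ paths in $E_N$ and has marginal $\mu_N$.

\begin{theorem}\label{th:ex}
For every $\epsilon\in(-1,0]$, and in particular for SQG, there is a stationary white noise solution of \eqref{eq:msqg}. Moreover, given an admissible process $x$ of order $N$ and $\eta\in(0,1)$, such a solution $\theta$ can be defined on an extension of the probability space of $x$ so that
\[
P\big(\pi_N\theta(t)=x(t)\text{ for all }t\ge0\big)\ge1-\eta .
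\]
\end{theorem}

Our second result answers the uniqueness question in the negative, in a range which includes some of the equations of \cite{NPST,FS}.

\begin{theorem}\label{th:nu}
There is $\epsilon_0>0$ such that for every $\epsilon\in(-1,\epsilon_0]$ there are stationary white noise solutions $\theta^1,\theta^2,\dots$ of \eqref{eq:msqg} with the following property. For $\mu$-a.e.\ $\vartheta$ and every $T>0$, the conditional laws of $\theta^i|_{[0,T]}$ given $\theta^i(0)=\vartheta$, $i\ge1$, span an infinite dimensional space of measures.
\end{theorem}

In deterministic terms, $\mu$-almost every initial condition admits infinitely many solutions in $C([0,T];H^{-1-})$, however small $T$ is. In stochastic terms, uniqueness in law fails even among stationary solutions whose marginal is exactly $\mu$. We also find that the Liouville operator is not essentially skew-adjoint for $0<\epsilon\le\epsilon_0$ (Corollary \ref{cor:def}). The constant $\epsilon_0$ is small, and uniqueness for $\epsilon_0<\epsilon\le1$ is not decided here. We do not claim that our solutions are limits of point vortices.

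Both proofs exploit the divergence in item 3. For $\epsilon\le0$, the force exerted by the high modes on a given mode has infinite variance, so an arbitrarily small change in their law produces any prescribed mean force. Cancelling errors by interactions of much higher frequencies is the idea of Christ \cite{Christ} and of convex integration. Nonlinearities given by absolutely convergent Fourier series are used, for instance, in \cite{GMPR}, and drifts that exist only after integration in time appear in the theory of energy solutions \cite{GJ}. The additional task here is to keep the marginal equal to $\mu$.

For $\epsilon>0$ the variance is finite and that argument fails. It is, however, of order $1/\epsilon$, and this suffices to construct weak eigenfunctions of the Liouville operator by a Neumann series. We write this operator with creation and annihilation operators, as Gubinelli and Perkowski \cite{GP} do for the Burgers generator, and we bound moments through contractions of kernels, in the spirit of \cite{NP}. In finite dimensions, the link between skew-adjointness and uniqueness goes back to Nelson and Aizenman; see \cite{Aiz,GKPZ}.

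\section{The nonlinear term in Fourier variables}

\subsection{White noise}

The spatial mean of $\theta$ is conserved and does not enter the nonlinear term. We therefore set it to zero; adding an independent $N(0,1)$ constant gives the white noise of \cite{FS}. Write $\theta=\sum_{k\in\Z^2_0}\theta_ke^{2\pi ik\cdot x}$, where $\Z_0^2=\Z^2\setminus\{0\}$. Under $\mu$ the $\theta_k$ are complex Gaussian variables with $\E|\theta_k|^2=1$, independent except for $\theta_{-k}=\bar\theta_k$. The norm of $L^p(\mu)$ is denoted by $\|\cdot\|_p$.

A \emph{state} $\x$ is a finite multiset in $\Z_0^2$, whose elements we call particles. We write $\x(k)$ for the multiplicity of $k$, $|\x|$ for the number of particles, $\Sigma\x$ for their sum and $K(\x)$ for their largest length, with $K(\emptyset)=0$. In sums over $k\in\x$ or $I\subset\x$, equal particles are regarded as distinct. The Wick monomials
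\[
\Psi_\x=\Big(\prod_{k\in\Z_0^2}\x(k)!\Big)^{-1/2}:\!\prod_{k\in\x}\theta_k\!:
\]
form an orthonormal basis of $L^2(\mu)$, and we identify $f$ with its coefficients $f(\x)$. The operator $a_k=\partial/\partial\theta_k$ and its adjoint $a_k^*=\theta_k-a_{-k}$ remove and add a particle $k$, with the usual square roots of multiplicities as factors.

We use three facts from \cite[Chapters 3--5]{Janson}. The product of two Wick monomials is the sum of the Wick monomials obtained from all partial pairings between them. The conditional expectation of a Wick product, given jointly Gaussian variables, is the Wick product of the conditional expectations. Finally, if $F$ belongs to the sum of the chaoses of order at most $d$, then
\begin{equation}\label{eq:hyper}
\|F\|_p\le(p-1)^{d/2}\|F\|_2\qquad(p\ge2).
\end{equation}

\subsection{Weak formulation of SQG and mSQG}

A \emph{pair} is a set $\{l,m\}$ of two linearly independent vectors of $\Z^2$. Sums over $l+m=k$ always run over pairs. For smooth functions, \eqref{eq:msqg} reads
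\[
\dot\theta_k=\sum_{l+m=k}b(l,m)\theta_l\theta_m,\qquad
b(l,m)=(2\pi)^{1-\epsilon}(l^\perp\cdot m)\big(|l|^{-1-\epsilon}-|m|^{-1-\epsilon}\big).
\]
We have $b(l,m)=b(m,l)=b(-l,-m)$ and
\begin{equation}\label{eq:cyc}
b(l,m)+b(m,n)+b(n,l)=0\qquad\text{if }l+m+n=0.
\end{equation}

\begin{lemma}\label{lem:b}
Let $k=l+m$.
\begin{itemize}
\item[i)] If $|l|\le|m|$, then $|b(l,m)|\le C|k|^2|l|^{-\epsilon}|m|^{-1}$ with an absolute constant $C$.
\item[ii)] If $|l|\ge4|k|$ and the angle between $l$ and $k$ lies in $[\pi/6,\pi/3]$, then $\frac34|l|\le|m|<|l|$ and $|b(l,m)|\ge\frac{1+\epsilon}6|k|^2|l|^{-1-\epsilon}$.
\item[iii)] The sum $\sum_{l+m=k}b(l,m)^2$ is at most $C_\epsilon|k|^{4-2\epsilon}$ if $\epsilon\in(0,1)$, and is infinite if $\epsilon\in(-1,0]$.
\end{itemize}
\end{lemma}

\begin{proof}
Note that $l^\perp\cdot m=l^\perp\cdot k$. For i), use
\[
1-(|l|/|m|)^{1+\epsilon}\le2(1-|l|/|m|)\le2|k|/|m|.
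\]
In ii) we have $|l^\perp\cdot k|\ge\frac12|l||k|$ and $|l|^2-|m|^2=2k\cdot l-|k|^2\ge\frac34|k||l|$. Hence $|l|-|m|\ge\frac38|k|$, and the mean value theorem gives the bound. Summation gives iii), since $|m|\ge\max(|l|,|k|/2)$ in i).
\end{proof}

For $\varphi\in C_c^\infty(\R^2)$ with integral one, let $\theta^\delta$ and $u^\delta$ be the convolutions of $\theta$ and $u$ with $\delta^{-2}\varphi(\cdot/\delta)$. Then, for $\phi\in C^\infty(\T^2)$,
\begin{equation}\label{eq:moll}
\langle\theta^\delta u^\delta,\nabla\phi\rangle
=\sum_k\phi_{-k}\sum_{l+m=k}\hat\varphi(\delta l)\hat\varphi(\delta m)\,b(l,m)\theta_l\theta_m .
\end{equation}

\begin{definition}\label{def:sol}
A white noise solution of \eqref{eq:msqg} is a process $\theta$ with paths in $C([0,\infty);H^{-1-})$ such that $\theta(t)$ has law $\mu$ for all $t$ and, for all $t$, $\phi$ and $\varphi$,
\[
\langle\theta(t),\phi\rangle=\langle\theta(0),\phi\rangle+\lim_{\delta\to0}\int_0^t\langle\theta^\delta(s)u^\delta(s),\nabla\phi\rangle\dd s\qquad\text{in probability.}
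\]
\end{definition}

If $\epsilon>0$, the series $B_k=\sum_{l+m=k}b(l,m)\theta_l\theta_m$ converges in $L^2(\mu)$. It also converges a.e., because its partial sums over $|l|,|m|\le N$ form a martingale. Thus \eqref{eq:moll} tends in $L^2(\mu)$ to $\sum_k\phi_{-k}B_k$. This limit is the double Wiener integral of the symmetrised kernel of the nonlinearity, which is the variable $\langle\theta\otimes\theta,H_\phi\rangle$ of \cite{FS}. So for $\epsilon>0$ the equation in Definition \ref{def:sol} is that of \cite{FS}, and it is equivalent to
\begin{equation}\label{eq:ode}
\theta_k(t)=\theta_k(0)+\int_0^tB_k(\theta(s))\dd s\qquad(k\in\Z_0^2).
\end{equation}

\section{Random phase dynamics}

In this section $\epsilon\in(-1,0]$. Set $\sn{f}=\sup_{t\le T}|\int_0^tf(s)\dd s|$. The \emph{defect} of an admissible process $x$ of order $N$ is
\[
V_k[x]=\dot x_k-\sum_{l+m=k,\ |l|,|m|\le N}b(l,m)x_lx_m\qquad(|k|\le N),
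\]
and we put $V_k[x]=0$ for $|k|>N$. We cancel the defect by adding modes with constant moduli and rapidly rotating phases.

\begin{lemma}\label{lem:ext}
Let $x$ be admissible of order $N$, $T>0$ and $\eta\in(0,1)$. On an extension of the probability space there is an admissible process $x'$ of order $N'\ge N+1$ such that the following hold with probability at least $1-\eta$:
\begin{itemize}
\item[i)] $\pi_Nx'=x$, and $|x'_l|$ is constant in time for $N<|l|\le N'$;
\item[ii)] $\sn{V_k[x']}\le\eta$ for $|k|\le N$;
\item[iii)] for every $k\in\Z_0^2$,
\[
\sum_{l+m=k,\ N<\max(|l|,|m|)\le N'}|b(l,m)|\,\sn{x'_lx'_m}\le\eta+2\sn{V_k[x]}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: choice of the modes.} Let $Z$ contain exactly one of $k,-k$ for each $0<|k|\le N$. Take a smooth bounded map $v:\mathbb C\to\mathbb C$ which is the identity on a large disc, and set $U_k=v(V_k[x])$, $U_{-k}=\bar U_k$ for $k\in Z$, and $U_k=0$ for $|k|>N$. We choose the disc so that, with probability at least $1-\eta/4$, $U_k=V_k[x]$ on $[0,T]$ for all $k$. Fix $\beta\in(0,\frac12)$ with $(1+\beta)^{|Z|}\le1+\eta/4$, and let $s_*=\max(5,4\beta^{-1}\sup|v|)$.

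Let $Y$ be a white noise independent of $x$. Say that two pairs overlap if the corresponding sets $\{\pm l,\pm m\}$ intersect. A pair with sum $k$ overlaps at most two other pairs with sum $k$, so these pairs can be divided into three families without overlaps. By Lemma \ref{lem:b}, $\sum b(l,m)^2=\infty$ over one of the families. Over this family the variables $|Y_lY_m|$ are i.i.d., and $\sum b(l,m)^2|Y_lY_m|^2=\infty$ a.s.\ by the three series theorem. We can therefore choose deterministic finite families $\mathcal P_k$, $k\in Z$, of non-overlapping pairs with sum $k$, lying in disjoint annuli inside some region $N<|l|\le N'$, such that with probability at least $1-\eta/4$
\begin{equation}\label{eq:sk}
s_k:=\Big(\sum_{\mathcal P_k}b(l,m)^2|Y_lY_m|^2\Big)^{1/2}\ge s_*\qquad\text{for all }k\in Z.
\end{equation}

\emph{Step 2: a change of phases.} Let $\mathcal T$ be the torus of all $y=(y_l)_{N<|l|\le N'}$ with $y_{-l}=\bar y_l$ and $|y_l|=|Y_l|$, and let $\M$ denote the average for its Haar measure. For $k\in Z$ put
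\[
S_k(y)=\sum_{\mathcal P_k}b(l,m)y_ly_m,\qquad \hat S_k=\frac{S_k}{\sqrt{1+|S_k|^2}},\qquad d_k=\tfrac12\M\big[S_k\overline{\hat S_k}\big].
\]
The products $y_ly_m$ in these sums have independent uniform phases. Hence $\M|S_k|^2=s_k^2$ and $\M|S_k|^4\le2s_k^4$, so that $\M|S_k|\ge s_k/\sqrt2$ by H\"older's inequality. On the event \eqref{eq:sk} this gives $d_k\ge\frac12(\M|S_k|-1)\ge s_k/4$. We define $w_k(t)=U_k(t)/d_k$ on this event and $w_k=0$ elsewhere. Then $|w_k|\le\beta$.

Mark one vector in each pair of $\mathcal P_k$. Let $O_k^\psi$ multiply the marked coordinates $y_l$ by $e^{i\psi}$, and their conjugates by $e^{-i\psi}$. This multiplies $S_k$ by $e^{i\psi}$ and leaves the other sums unchanged. Let $\Phi_w(y)$ be obtained from $y$ by applying all the $O_k^{\psi_k}$, where $\psi_k\in\R$ solves
\[
\psi_k+\Im\big(\bar w_k\hat S_k(y)e^{i\psi_k}\big)=0.
\]
The left side has derivative at least $\frac12$ in $\psi_k$, so the solution is unique and smooth in $(w,y)$. On an orbit $\xi\mapsto O_k^\xi y$, the old and new angles satisfy $\xi=\xi'+\Im(\bar w_k\hat S_k(y)e^{i\xi'})$. Computing $\mathrm d\xi/\mathrm d\xi'$, we see that the image of the Haar measure under $\Phi_w$ has density
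\begin{equation}\label{eq:dens}
D_w=\prod_{k\in Z}\big(1+\Re(\bar w_k\hat S_k)\big)\le1+\eta/4.
\end{equation}
This density depends only on the phases of the selected products. Therefore $\M[y_lD_w]=0$ for all $l$, and $\M[y_ly_mD_w]=0$ for every pair which is in none of the families $\pm\mathcal P_k$. For $\{l,m\}\in\mathcal P_k$, independence of the factors in \eqref{eq:dens} and invariance of $\M$ under $O_k^\psi$ give, on the event \eqref{eq:sk},
\[
\M[y_ly_mD_w]=c_{lm}U_k,\qquad c_{lm}=\frac{\M\big[y_ly_m\overline{\hat S_k}\big]}{2d_k}.
\]
The $c_{lm}$ do not depend on time. By the definition of $d_k$, and by the inequalities of Cauchy--Schwarz and Bessel,
\begin{equation}\label{eq:c}
\sum_{\mathcal P_k}b(l,m)c_{lm}=1,\qquad\sum_{\mathcal P_k}|b(l,m)c_{lm}|\le\frac{s_k}{2d_k}\le2.
\end{equation}
Set $c_{-l,-m}=\bar c_{lm}$, and $c_{lm}=0$ for all remaining pairs.

\emph{Step 3: averaging.} Choose real numbers $\nu_l=-\nu_{-l}$, otherwise rationally independent. Put
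\[
Y^\gamma(t)=(e^{i\gamma\nu_lt}Y_l)_{N<|l|\le N'},\qquad\tilde x(t)=x(t)+\Phi_{w(t)}(Y^\gamma(t)).
\]
The process $\tilde x$ has smooth paths. It is stationary, being a fixed function of the stationary process $(x,\dot x,Y^\gamma)$. If $F$ is continuous on $[0,T]\times\mathcal T$, then
\[
\sup_{t\le T}\Big|\int_0^t\big(F(s,Y^\gamma(s))-\M F(s,\cdot)\big)\dd s\Big|\to0\qquad(\gamma\to\infty).
\]
Indeed, this holds for a smooth function of time multiplied by a character, and sums of such products are dense. By Step 2 we can thus fix $\gamma$ so large that, on the event \eqref{eq:sk} and outside an event of probability $\eta/4$,
\[
\sum_{\{l,m\}:\ N<\max(|l|,|m|)\le N'}|b(l,m)|\,\sn{\tilde x_l\tilde x_m-c_{lm}U_{l+m}}\le\eta .
\]
Together with \eqref{eq:c}, this shows that $\tilde x$ satisfies i)--iii) with probability at least $1-3\eta/4$.

\emph{Step 4: restoring the marginal.} Given $x$ and the moduli $|Y_l|$, the point $Y^\gamma(t)$ is uniform on $\mathcal T$. By \eqref{eq:dens}, the marginal $\tilde\mu$ of $\tilde x$ is at most $(1+\eta/4)\mu_{N'}$. Hence $\mu_{N'}=q\tilde\mu+(1-q)\mu'$, where $q=(1+\eta/4)^{-1}$ and $\mu'$ is a probability measure. Using an independent coin, let $x'=\tilde x$ with probability $q$, and otherwise let $x'$ be constant in time with law $\mu'$. Then $x'$ is admissible, and $1-q\le\eta/4$.
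\end{proof}

\section{Eigenfunctions of the Liouville operator}\label{sec:eig}

In this section $L$ is a large number, fixed after Lemma \ref{lem:contr}, and
\[
0<\epsilon\le\frac1L,\qquad\alpha=2-\epsilon,\qquad\lambda=e^L,\qquad\rho=\frac{\sqrt\lambda}4,\qquad p=20L,\qquad\gamma=\frac{8\log2}L .
\]
We assume from the start that $L\ge12$ and $p^2\le\rho$. In particular $\epsilon\le\frac14$ and $\gamma\le\frac12$. \emph{The letters $c,C$ denote absolute constants, independent of $L$ and $\epsilon$.} Constants $C'$ may depend on $L$ and $\epsilon$, and on nothing else.

\subsection{Splitting and merging of particles}

Let $\mathcal C$ be the algebra of smooth functions of finitely many modes whose derivatives of all orders grow at most polynomially. The Liouville operator is $\cL F=\sum_kB_k\,a_kF$, $F\in\mathcal C$. For $f,h\in L^2(\mu)$ we say that $\cL f=h$ \emph{weakly} if
\[
\int f\,\cL F\dd\mu=-\int hF\dd\mu\qquad\text{for all }F\in\mathcal C.
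\]
It suffices to test with polynomials, since they are dense in $W^{1,4}(\mu_N)$ and $B_k\in L^4(\mu)$.

Insert $\theta_l=a_l^*+a_{-l}$ in $\cL$. By \eqref{eq:cyc} the terms with three annihilation operators cancel, and the coefficient of $a_{l+m}^*a_la_m$ is $b(l+m,-l)+b(l+m,-m)=-b(l,m)$. So, on polynomials,
\[
\cL=\cA-\cA^*,\qquad\cA=\sum_{\{l,m\}}b(l,m)a_l^*a_m^*a_{l+m}.
\]
We write $\x\to\y$ if $\y$ is obtained from $\x$ by splitting a particle $k$ into a pair $\{l,m\}$ with sum $k$. The two states determine $k$ and the pair. The inverse operation is called merging. The corresponding matrix element of $\cA$ is
\[
A(\x,\y)=b(l,m)\sqrt{\x(k)\y(l)\y(m)}.
\]
For $f\in L^2(\mu)$ define
\begin{equation}\label{eq:L}
(\cL f)(\y):=-\langle f,\cL\Psi_\y\rangle=\sum_{\x:\,\x\to\y}A(\x,\y)f(\x)-\sum_{\x:\,\y\to\x}A(\y,\x)f(\x).
\end{equation}
For each $\y$ this is continuous in $f$, and $\cL f=h$ weakly if and only if $(\cL f)(\y)=h(\y)$ for all $\y$.

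We need two consequences of Lemma \ref{lem:b}. First, let $\beta(l,m)=b(l,m)^2(|l||m|)^{-1/2}$. For $|l|\le|m|$ it is at most $C|k|^4|l|^{-1/2-2\epsilon}\max(|l|,|k|)^{-5/2}$. Hence
\begin{equation}\label{eq:beta}
\beta(l,m)\le C|k|^{3/2},\qquad\sum_{l+m=k}\beta(l,m)\le C|k|^{2\alpha-1}.
\end{equation}
Second, let $W(k)$ be the set of pairs with sum $k$ and $2\lambda|k|\le|l|,|m|\le\lambda^2|k|$. Then
\begin{equation}\label{eq:sigma}
\sigma_k^2:=\sum_{W(k)}b(l,m)^2\ge cL|k|^{2\alpha},\qquad\frac{b(l,m)^2}{\sigma_k^2}\le\frac C{|k|^2}\quad\text{on }W(k).
\end{equation}
For the first bound, sum Lemma \ref{lem:b} ii) over $3\lambda|k|\le|l|\le\lambda^2|k|$. In this range $|l|^{-2\epsilon}\ge e^{-4}|k|^{-2\epsilon}$, and the sum of $|l|^{-2}$ over the sector is at least $cL$. The second bound then follows from Lemma \ref{lem:b} i). The factor $L$ in \eqref{eq:sigma} will make our series converge.

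\subsection{The Neumann series}

Fix $k_0\in\Z_0^2$ with $\kappa:=|k_0|\ge\lambda$, and $\omega\in\mathbb C$ with $|\omega|\le\kappa^\alpha$. In each nonempty state choose a particle of maximal length, called its \emph{top}. We define sets of states $\cG_n$ and $\cE_n$ recursively.
\begin{itemize}
\item $\cG_0$ contains only the state $\{k_0\}$. Its particle is called \emph{leading}.
\item $\cE_n$ consists of $\cG_n$ and of the states obtained from $\cG_n$ by splitting one particle, or by merging one pair other than the leading pair.
\item $\cG_{n+1}$ consists of the states $\z$ obtained from some $\y\in\cE_n$ by splitting its top $k$ into a pair from $W(k)$. This is the \emph{leading pair} of $\z$.
\end{itemize}
The leading particles of $\z$ have length at least $K(\z)/2$, and all others have length at most $K(\z)/(2\lambda)$. So $\z$ determines its leading pair and its parent $\y$. If $\y\in\cE_n$ is obtained from $\x\in\cG_n$, then
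\begin{equation}\label{eq:half}
K(\y)\ge K(\x)/2,
\end{equation}
because a merging spares a leading particle, and a splitting leaves a piece of at least half the length. Put $D(\x)=\sum_{k\in\x}(|k|/K(\x))^{1/2}$. Then $D(\y)\le\sqrt2D(\x)+2$ and $D(\z)\le2+D(\y)/\sqrt{2\lambda}$. By induction, $D\le7$ on $\cE_n$ and
\begin{equation}\label{eq:G}
\Sigma\x=k_0,\qquad|\x|\le2n+1,\qquad K(\x)\ge\kappa\lambda^n\ge\lambda^{n+1},\qquad D(\x)\le3\qquad(\x\in\cG_n).
\end{equation}

For $f$ supported on $\cG_n$, define a function $\cR f$ supported on $\cE_n$ by
\[
(\cR f)(\y)=\sum_{\x:\,\x\to\y}A(\x,\y)f(\x)-\sideset{}{'}\sum_{\x:\,\y\to\x}A(\y,\x)f(\x)-i\omega f(\y).
\]
The prime means that $\x\in\cG_n$ and that the pair created by $\y\to\x$ is not the leading pair of $\x$. By \eqref{eq:half} the sums are finite. For $e$ supported on $\cE_n$, define $\cS e$ on $\cG_{n+1}$ by
\[
(\cS e)(\z)=\frac{b(l,m)}{\sqrt{\y(k)}\,\sigma_k^2}\,e(\y),
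\]
where $\y$ is the parent of $\z$, $\{l,m\}$ is the leading pair and $k=l+m$. When $f=\cS e$, the terms omitted by the prime add up to $e(\y)$. Hence, provided $\cS e\in L^2(\mu)$,
\begin{equation}\label{eq:tel}
(\cL-i\omega)\cS e=\cR\cS e-e .
\end{equation}
We set $g_0=\theta_{k_0}$ and $g_{n+1}=\cS\cR g_n$.

We will need high moments of $g_n$. To obtain them we use a norm which also measures how often a group of particles has a prescribed sum. For $q\in\Z^2$ let
\[
\Theta_q(\x)=K(\x)^\gamma\sum_{I\subset\x,\ \Sigma I=q}\rho^{|I|}\,\frac{K(\x\setminus I)}{K(\x)} .
\]
The term $I=\emptyset$ shows that $\Theta_0(\x)\ge K(\x)^\gamma$. For $\x\in\cG_n$, define $\Theta_q^+(\x)$ in the same way, but with an extra factor $\rho$ whenever $I$ contains a leading particle. For $f$ supported on $\cG_n$ put
\[
\|f\|_*^2=\sup_q\sum_\x\Theta_q^+(\x)|f(\x)|^2 .
\]

\begin{lemma}\label{lem:contr}
If $f$ is supported on $\cG_n$, then $\|\cS\cR f\|_*^2\le CL^{-1}\|f\|_*^2$.
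\end{lemma}

\begin{proof}
\emph{Step 1: a pointwise bound for $\cR$.} For a splitting $\x\to\y$ of $k$ into $\{l,m\}$ put
\[
w(\x,\y)=\y(l)\y(m)\frac{(|l||m|)^{1/2}}{K(\y)},\qquad v(\x,\y)=\x(k)\beta(l,m)K(\y)^{1-2\alpha}.
\]
Then $A(\x,\y)^2=v(\x,\y)w(\x,\y)K(\y)^{2\alpha}$. Since $K(\y)\ge K(\x)/2$ for every splitting, \eqref{eq:beta} and the definition of $D$ give
\begin{equation}\label{eq:schur}
\sum_{\y:\,\x\to\y}v(\x,\y)\le CD(\x),\qquad\sum_{\x:\,\x\to\y}w(\x,\y)\le D(\y)^2 .
\end{equation}
Apply the Cauchy--Schwarz inequality to the two sums in $\cR f$. Using \eqref{eq:schur}, \eqref{eq:half}, $D\le7$ and $|\omega|\le\kappa^\alpha$, we get
\begin{equation}\label{eq:point}
\frac{|\cR f(\y)|^2}{K(\y)^{2\alpha}}\le C\Big(\sum_{\x:\,\x\to\y}v(\x,\y)|f(\x)|^2+\sideset{}{'}\sum_{\x:\,\y\to\x}w(\y,\x)|f(\x)|^2+|f(\y)|^2\Big).
\end{equation}

\emph{Step 2: the weights under $\cR$.} Fix $\x\in\cG_n$ and write $K=K(\x)$. We claim that
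\begin{equation}\label{eq:wR}
\sum_{\y:\,\x\to\y}v(\x,\y)\Theta_q(\y)+\sideset{}{'}\sum_{\y:\,\y\to\x}w(\y,\x)\Theta_q(\y)\le C\big(\Theta_q^+(\x)+K^\gamma\big).
\end{equation}
In the second sum, undoing the merging maps each $J\subset\y$ injectively to some $I\subset\x$ with the same sum, with $|J|\le|I|$ and $K(\y\setminus J)\le2K(\x\setminus I)$. By \eqref{eq:half}, $\Theta_q(\y)\le4\Theta_q(\x)$, and \eqref{eq:schur} applies.

The first sum equals
\[
\sum_{k\in\x}\ \sum_{l+m=k}\beta(l,m)K(\y)^{1-2\alpha+\gamma}\sum_{J\subset\y,\ \Sigma J=q}\rho^{|J|}\frac{K(\y\setminus J)}{K(\y)} .
\]
Negative powers of $K(\y)$ can be bounded by \eqref{eq:half}. We distinguish three kinds of $J$.

(a) $J$ contains both $l$ and $m$. Let $I\subset\x$ be obtained by merging them. After summation over $\{l,m\}$, the contribution of $(k,I)$ is at most $C\rho(|k|/K)^{2\alpha-1}$ times the term of $I$ in $\Theta_q(\x)$. If $k$ is leading, the factor $\rho$ is included in $\Theta_q^+$. If not, then $\rho|k|/K\le1$. In both cases the contribution is at most $C(|k|/K)^{2\alpha-2}$ times the term of $I$ in $\Theta_q^+(\x)$.

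(b) $J$ contains neither $l$ nor $m$. Take $I=J$. Since $k\notin I$,
\[
\frac{K(\y\setminus J)}{K(\y)}\le1\le\frac K{|k|}\cdot\frac{K(\x\setminus I)}K,
\]
and we reach the same bound as in (a). As $\sum_{k\in\x}(|k|/K)^{2\alpha-2}\le D(\x)\le3$, cases (a) and (b) contribute at most $C\Theta_q^+(\x)$ in total.

(c) $J$ contains exactly one of $l,m$. Once $k$ and the other particles of $J$ are chosen, the condition $\Sigma J=q$ determines the pair. So there are at most $|\x|2^{|\x|}\le4^{|\x|}$ terms. By the first bound in \eqref{eq:beta}, each is at most $CK^{5/2-2\alpha+\gamma}\rho^{|\x|}\le CK^{\gamma-1}\rho^{|\x|}$. By \eqref{eq:G}, $(4\rho)^{|\x|}\le\lambda^{n+1/2}\le K$. The total is at most $CK^\gamma$, and \eqref{eq:wR} follows.

\emph{Step 3: the weights under $\cS$.} Let $\y\in\cE_n$ have top $k$, and let $\z$ denote its child with leading pair $\{l,m\}$. We claim that
\begin{equation}\label{eq:wS}
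\sum_{W(k)}\frac{b(l,m)^2}{\sigma_k^2}\,\Theta_q^+(\z)\le C\big(\Theta_q(\y)+K(\y)^\gamma\big).
\end{equation}
The coefficients on the left add up to one. Moreover $K(\z)^\gamma\le\lambda^{2\gamma}K(\y)^\gamma=2^{16}K(\y)^\gamma$. Consider the same three kinds of $J\subset\z$.

In case (a) the term of $J$ is at most $2^{16}\rho^2/(2\lambda)\le C$ times the term of the corresponding $I\subset\y$, because $K(\z)\ge2\lambda K(\y)$. In case (b) the two quotients of maximal lengths equal one and there is no extra factor $\rho$. In case (c) there are at most $2^{|\y|}$ choices of $J$ together with the pair. Since $|\y|\le2n+2$ and $|k|\ge\lambda^{n+1}/2$, by \eqref{eq:sigma} they contribute at most
\[
C(2\rho)^{2n+3}\lambda^{-2n-2}K(\y)^\gamma\le CK(\y)^\gamma .
\]
This proves \eqref{eq:wS}.

Now use \eqref{eq:wS} and \eqref{eq:sigma}, and then \eqref{eq:point} and \eqref{eq:wR}:
\begin{align*}
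\sum_\z\Theta_q^+(\z)|\cS\cR f(\z)|^2&\le\frac CL\sum_\y\big(\Theta_q(\y)+\Theta_0(\y)\big)\frac{|\cR f(\y)|^2}{K(\y)^{2\alpha}}\\
&\le\frac CL\sum_\x\big(\Theta_q^+(\x)+\Theta_0^+(\x)\big)|f(\x)|^2 .\qedhere
\end{align*}
\end{proof}

We now fix $L$ so large that $CL^{-1}\le\frac14$ in Lemma \ref{lem:contr}, and we set $\epsilon_0=1/L$. Since $\|g_0\|_*^2=\kappa^\gamma$,
\begin{equation}\label{eq:gn}
\|g_n\|_*^2\le4^{-n}\kappa^\gamma,\qquad\text{and in particular }\|g_n\|_2\le2^{-n}.
\end{equation}

\subsection{Moments and truncation}

Inequality \eqref{eq:hyper} loses a factor of about $\sqrt p$ for each particle, which is too much for us. The weights $\Theta_q$ reduce this factor to $2$.

\begin{lemma}\label{lem:mom}
Let $n\ge1$, and let $F$ be supported on finitely many states of $\cG_n$, each with $d$ particles. Suppose that for all $q$
\[
\sum_\x|F(\x)|^2\sum_I\rho^{|I|}\le Q,
\]
where $I$ runs over the subsets of $\x$ with sum $q$ which do not contain the top. Then $\|F\|_p^2\le p\,4^dQ$.
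\end{lemma}

\begin{proof}
The top has multiplicity one, so $F=\sum_ka_k^*F_k$, where $F_k$ is the sum of $F(\x)\Psi_{\x\setminus\{k\}}$ over the states with top $k$. Let $\theta',\theta''$ be independent white noises and $\theta=(\theta'+\theta'')/\sqrt2$. The rule for conditioning Wick products gives
\[
F(\theta)=2^{d/2}\,\E\Big[\sum_k\theta_k''F_k(\theta')\,\Big|\,\theta\Big].
\]
By Jensen's inequality, and by \eqref{eq:hyper} in the variable $\theta''$,
\begin{equation}\label{eq:dec}
\|F\|_p^2\le2^dp\,\Big\|\sum_k|F_k|^2\Big\|_{p/2}.
\end{equation}

Let $h=d-1$. For a tuple $\mathbf a$ of modes write $\theta_{\mathbf a}=\prod_i\theta_{a_i}$. Then $F_k=(h!)^{-1/2}\sum_{\mathbf a}f_k(\mathbf a):\!\theta_{\mathbf a}\!:$, where $f_k$ is a symmetric function of $h$ modes. If $\x$ has top $k$, the sum of $|f_k|^2$ over the orderings of $\x\setminus\{k\}$ is $|F(\x)|^2$. The product formula gives
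\[
\sum_k|F_k|^2=\sum_{r=0}^h\binom hr\frac1{r!}\sum_{\mathbf a,\mathbf a'}\Gamma_r(\mathbf a,\mathbf a'):\!\theta_{\mathbf a}\bar\theta_{\mathbf a'}\!:,\qquad
\Gamma_r(\mathbf a,\mathbf a')=\sum_{k,\mathbf c}f_k(\mathbf a,\mathbf c)\overline{f_k(\mathbf a',\mathbf c)},
\]
where now $\mathbf a,\mathbf a'$ have length $r$ and $\mathbf c$ has length $h-r$. The sum over $\mathbf a,\mathbf a'$ lies in the chaos of order $2r$. Its $L^2$-norm is at most $\sqrt{(2r)!}\,\|\Gamma_r\|_{HS}\le2^rr!\,\|\Gamma_r\|_{HS}$.

The matrix $\Gamma_r$ is positive semidefinite, with trace $\|F\|_2^2\le Q$. All states have sum $k_0$, so $\Gamma_r(\mathbf a,\mathbf a')=0$ unless $\Sigma\mathbf a=\Sigma\mathbf a'$. By hypothesis, the diagonal block $\Sigma\mathbf a=q$ has trace at most $\rho^{-r}Q$. Hence all eigenvalues are at most $\rho^{-r}Q$, and $\|\Gamma_r\|_{HS}^2\le\rho^{-r}Q^2$. By \eqref{eq:hyper} and $p^2\le\rho$,
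\[
\Big\|\sum_k|F_k|^2\Big\|_{p/2}\le Q\sum_{r=0}^h\binom hr p^r\rho^{-r/2}\le2^hQ.
\]
Inserting this in \eqref{eq:dec} completes the proof.
\end{proof}

\begin{theorem}\label{th:eig}
The function $g=\sum_ng_n$ satisfies $\cL g=i\omega g$ weakly. Let $G_j$ be its part supported on the states with $\kappa\lambda^j\le K(\x)<\kappa\lambda^{j+1}$. Then $g=\sum_{j\ge0}G_j$, $G_0=\theta_{k_0}$, and $G_j$ is a polynomial of degree at most $2j+1$ with
\[
\|G_j\|_p\le8\sqrt p\;8^{-j}.
\]
\end{theorem}

\begin{proof}
The series converges in $L^2(\mu)$ by \eqref{eq:gn}. We have $(\cL-i\omega)g_0=\cR g_0$, so \eqref{eq:tel} gives $(\cL-i\omega)(g_0+\dots+g_n)=\cR g_n$. By \eqref{eq:half} and \eqref{eq:G}, the right side vanishes at any given state when $n$ is large. The equation follows from the continuity of \eqref{eq:L}.

By \eqref{eq:G}, $G_0=g_0$, and for $j\ge1$ only $g_1,\dots,g_j$ contribute to $G_j$. Consider the part of the contribution of $g_n$ which has $d$ particles. By \eqref{eq:gn}, Lemma \ref{lem:mom} applies to it with $Q=(\kappa\lambda^j)^{-\gamma}4^{-n}\kappa^\gamma=2^{-8j}4^{-n}$. Thus
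\[
\|G_j\|_p\le\sqrt p\;16^{-j}\sum_{n=1}^j2^{-n}\sum_{d\le2n+1}2^d\le8\sqrt p\;8^{-j}.\qedhere
\]
\end{proof}

Different values of $k_0$ give orthogonal functions $g$, by \eqref{eq:G}. Taking $\omega=\pm i$, we obtain:

\begin{corollary}\label{cor:def}
For $0<\epsilon\le\epsilon_0$, both deficiency indices of the symmetric operator $i\cL$ with domain $\mathcal C\subset L^2(\mu)$ are infinite.
\end{corollary}

To turn $g$ into a probability density we have to make it bounded. It is essential that the error in doing so decays like a high power of the truncation level.

\begin{lemma}\label{lem:trunc}
For every $M\ge1$ there are $\tilde g,\zeta\in L^2(\mu)$ such that $\cL\tilde g=i\omega\tilde g+\zeta$ weakly and
\[
|\tilde g|\le4M,\qquad\|\tilde g-g\|_2\le C'M^{-5},\qquad\|\zeta\|_2\le C'\kappa^\alpha M^{-5}.
\]
\end{lemma}

\begin{proof}
Let $F$ be a polynomial of degree at most $d$ in the modes $|k|\le N$. The Cauchy--Schwarz inequality with weights $\y(l)\y(m)$, together with Lemma \ref{lem:b} iii), gives
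\[
\|\cA F\|_2^2\le(d+1)^2\sum_\x|F(\x)|^2\sum_{k\in\x}\|B_k\|_2^2\le C'(d+1)^3N^{2\alpha}\|F\|_2^2 .
\]
A bound of the same form holds for $\cA^*F$, because this polynomial involves only modes $|k|\le2N$ and $\|\cA^*F\|_2^2=\langle F,\cA\cA^*F\rangle$. By \eqref{eq:hyper} and Theorem \ref{th:eig},
\[
\|\cL G_j\|_8\le C'7^{j+1}(2j+2)^{3/2}(\kappa\lambda^{j+1})^\alpha8^{-j}\le C'\kappa^\alpha\lambda^{2j}.
\]

Let $\chi:\mathbb C\to[0,1]$ be smooth, equal to $1$ on the unit disc and to $0$ outside the disc of radius $2$. Put
\[
\chi_j=\chi(2^jG_j/M),\qquad X_n=\chi_0\cdots\chi_n\in\mathcal C,\qquad\tilde g=g\lim_nX_n .
\]
Then $|\tilde g|\le\sum_j2^{1-j}M=4M$. Outside $\Omega_j=\{|G_j|>2^{-j}M\}$ we have $\chi_j=1$ and $\cL\chi_j=0$. Chebyshev's inequality with exponent $p=20L$ gives
\[
\mu(\Omega_j)^{1/4}\le C'(4^{-j}/M)^{5L}\le C'M^{-5}\lambda^{-5j}.
\]
Since $\|g\|_8\le C'$, H\"older's inequality yields the bound on $\tilde g-g$, and also
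\[
\|g\,\cL\chi_j\|_2\le C2^j\|g\|_8\|\cL G_j\|_8\,\mu(\Omega_j)^{1/4}\le C'\kappa^\alpha M^{-5}\lambda^{-j}.
\]
By the Leibniz rule and dominated convergence, $g\,\cL X_n$ converges in $L^2(\mu)$ to some $\zeta$ with the stated bound. Testing the equation for $g$ with $X_nF$, $F\in\mathcal C$, shows that $\cL(gX_n)=i\omega gX_n+g\,\cL X_n$ weakly. Now let $n\to\infty$.
\end{proof}

\section{Construction of the white noise solutions}

\subsection{SQG and more singular velocities}

\begin{proof}[Proof of Theorem \ref{th:ex}]
Admissible processes exist, for instance those constant in time, so it suffices to prove the second statement. Put $x^0=x$. For $n\ge1$ let $x^n$, of order $N_n$, be obtained from $x^{n-1}$ by Lemma \ref{lem:ext} with the parameters $T=n$ and $2^{-n}\eta$. By the Borel--Cantelli lemma there is a.s.\ an index $n_0$ such that i)--iii) hold at all steps $n>n_0$. So for each $k$ the path $x_k^n$ is eventually independent of $n$, and we call it $\theta_k$. We have
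\[
P\big(\pi_{N_n}\theta(t)=x^n(t)\text{ for all }t\big)\ge1-2^{-n}\eta\qquad(n\ge0).
\]
For $n=0$ this is the required estimate. Letting $n\to\infty$ shows that $\theta$ is stationary with marginal $\mu$. Almost surely $\theta(0)\in H^{-1-}$, each $\theta_k$ is continuous, and $|\theta_k|$ is constant in time for $|k|>N_{n_0}$. By dominated convergence the paths are continuous in $H^{-1-}$.

Fix such a path and $T>0$, and enlarge $n_0$ so that $n_0\ge T$. By ii),
\begin{equation}\label{eq:defect}
\sn{V_k[x^n]}\le2^{-n}\qquad\text{if }n>n_0\text{ and }|k|\le N_{n-1}.
\end{equation}
Let $A_k^n$ be the sum of $|b(l,m)|\sn{\theta_l\theta_m}$ over the pairs with sum $k$ and $|l|,|m|\le N_n$. By iii),
\[
A_k^n\le A_k^{n-1}+2^{-n}+2\sn{V_k[x^{n-1}]}\qquad(n>n_0).
\]
Let $j\ge n_0$ be the first index with $|k|\le N_j$. The defects $V_k[x^n]$ vanish for $n_0\le n<j$. Therefore
\[
A_k^j\le1+\max_{k'}A_{k'}^{n_0},\qquad\sn{V_k[x^j]}\le2\sup_{t\le T}|\theta_k(t)|+A_k^j .
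\]
The later defects are controlled by \eqref{eq:defect}. Since the path is bounded in $H^{-2}$ on $[0,T]$, we obtain
\begin{equation}\label{eq:abs}
\sum_{l+m=k}|b(l,m)|\,\sn{\theta_l\theta_m}\le C_{\theta,T}|k|^2\qquad(k\in\Z_0^2).
\end{equation}
Letting $n\to\infty$ in \eqref{eq:defect} now gives
\[
\theta_k(t)-\theta_k(0)=\sum_{l+m=k}b(l,m)\int_0^t\theta_l(s)\theta_m(s)\dd s\qquad(t\le T).
\]
Integrate \eqref{eq:moll} in time. By \eqref{eq:abs} and dominated convergence, the identity of Definition \ref{def:sol} holds. The limit even exists almost surely, locally uniformly in time, for all $\phi$ and $\varphi$ at once.
\end{proof}

\subsection{mSQG with small smoothing}

We use the superposition principle in $\R^\infty$ of Ambrosio and Trevisan \cite[Theorem 7.1]{AT}, in the following special case. Let $\nu$ be a Borel probability measure on $\R^\infty$, and let $\mathbf v$ be a Borel vector field with all components in $L^1(\nu)$. Suppose that $\int\mathbf v\cdot\nabla F\dd\nu=0$ for all smooth cylindrical $F$ which are bounded together with their derivatives. Then for every $T$ there is a probability measure on $C([0,T];\R^\infty)$, with all time marginals equal to $\nu$, concentrated on curves which solve $\dot X=\mathbf v(X)$ componentwise in integral form.

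\begin{lemma}\label{lem:proc}
Let $0<\epsilon\le\epsilon_0$, let $k_0$, $\omega$, $M$ and $\tilde g$ be as in Section \ref{sec:eig}, and assume that $\omega$ is real. There is a stationary process $(\theta,z)$ such that $\theta$ is a white noise solution, $z$ takes values in the unit circle, and
\begin{gather}
\E\big[F(\theta(t))\bar z(t)\big]=\frac1{16M}\int F\,\overline{\tilde g}\dd\mu\qquad(F\in L^2(\mu)),\label{eq:corr}\\
\big(\E|z(t)-e^{i\omega t}z(0)|^2\big)^{1/2}\le C't\kappa^\alpha M^{-6}.\label{eq:clock}
\end{gather}
\end{lemma}

\begin{proof}
Write $z=e^{i\psi}$ and define
\[
\varrho=1+\frac{\Re(\bar z\tilde g)}{8M}\in\Big[\frac12,\frac32\Big],\qquad\nu=\varrho\,\Big(\mu\otimes\frac{\mathrm d\psi}{2\pi}\Big),\qquad\tilde\omega=\omega+\frac{\Im(\bar z\zeta)}{8M\varrho}.
\]
The first marginal of $\nu$ is exactly $\mu$, and \eqref{eq:corr} holds for any variable with law $\nu$. By Lemma \ref{lem:trunc},
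\[
\cL\varrho+\omega\,\partial_\psi\varrho=\frac{\Re(\bar z\zeta)}{8M}=-\partial_\psi\frac{\Im(\bar z\zeta)}{8M},
\]
that is, $\cL\varrho+\partial_\psi(\tilde\omega\varrho)=0$ weakly. So the superposition principle applies to $\nu$ and to the system
\[
\dot\theta_k=B_k(\theta),\qquad\dot z=i\tilde\omega(\theta,z)z,
\]
whose components lie in $L^2(\nu)$. The truncation error $\zeta$ affects only the equation for $z$.

To obtain stationarity, take a solution on $[0,2n]$ with marginals $\nu$, shift it by an independent time uniform in $[0,n]$, and stop it at time $n$. Each coordinate is bounded in mean square in $H^1(0,T)$, uniformly in $n$. So the resulting laws are tight in $C([0,\infty);\R^\infty)$. Every limit point is stationary with marginal $\nu$. It is again concentrated on solutions: each component of the vector field can be approximated in $L^1(\nu)$ by bounded continuous functions, and the resulting error in the integral equation is uniformly small because the marginals are fixed. In particular \eqref{eq:ode} holds. Estimate \eqref{eq:clock} follows from $\|\tilde\omega-\omega\|_{L^2(\nu)}\le\|\zeta\|_2/M$.

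It remains to check continuity in $H^{-1-}$. For every integer $n\ge1$, by \eqref{eq:ode} and Lemma \ref{lem:b} iii),
\[
\E\sup_{t\le T}|\theta_k(t)|^{2n}\le\int\big(|\theta_k|^{2n}+2nT|\theta_k|^{2n-1}|B_k|\big)\dd\mu\le C_{n,T,\epsilon}|k|^2 .
\]
Hence $\E\sup_{t\le T}|\theta_k(t)|^2\le C_{n,T,\epsilon}|k|^{2/n}$. It follows that a.s.\ $\sum_k|k|^{-2-2\delta}\sup_{t\le T}|\theta_k(t)|^2<\infty$ for all $\delta,T>0$, which gives the continuity.
\end{proof}

\subsection{Non-uniqueness for a.e.\ initial condition}

We can now force one Fourier mode to oscillate, at least in part, at a frequency of our choice. A single law cannot accommodate all these choices.

\begin{proof}[Proof of Theorem \ref{th:nu}]
We first specify a countable family of solutions.
\begin{itemize}
\item If $\epsilon\le0$, let $k_0=(1,0)$. For integers $j\ge1$ and $n\ge2$, apply Theorem \ref{th:ex} with $N=1$ and $\eta=1/n$ to the admissible process with $x_{\pm k_0}(t)=e^{\pm ijt}x_{\pm k_0}(0)$ and the other modes constant.
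\item If $\epsilon>0$, take the solutions of Lemma \ref{lem:proc} for all $k_0$ with $\kappa=|k_0|\ge\lambda$, all integers $M\ge1$ and all $\omega=\omega_j:=j\kappa^\alpha M^{-3}$, $j=1,\dots,M^3$.
\end{itemize}
Enumerate the family as $\theta^1,\theta^2,\dots$. It suffices to treat a fixed $T$, and then to let $T$ run through a sequence tending to zero. Let $P^i$ be the law of $\theta^i|_{[0,T]}$ and $P^i_\vartheta$ its conditional law given $\theta^i(0)=\vartheta$. Set $\bar P=\sum_i2^{-i}P^i$ and $\bar P_\vartheta=\sum_i2^{-i}P^i_\vartheta$.

Suppose that the $P^i_\vartheta$ span a finite dimensional space, and choose a basis among them. All $P^i_\vartheta$ have total variation one, so their coordinates in this basis are bounded. Hence there is an integer $R$ such that $\vartheta$ belongs to the measurable set
\[
U=U_R=\{\vartheta:\ P^i_\vartheta\le R\bar P_\vartheta\text{ for all }i\}.
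\]
We have to show that $\mu(U)=0$ for each $R$. Assume that $\mu(U)>0$. For every nonnegative measurable function $H$ of the path,
\begin{equation}\label{eq:dom}
\int1_U(\theta(0))H\dd P^i\le R\int H\dd\bar P\qquad\text{for all }i.
\end{equation}

\emph{The case $\epsilon\le0$.} The events $\{\theta_{k_0}(t)=e^{ijt}\theta_{k_0}(0)\ne0\text{ for all }t\le T\}$, $j\ge1$, are disjoint. By \eqref{eq:dom} with $n\to\infty$, each of them has $\bar P$-probability at least $\mu(U)/R$. This is impossible.

\emph{The case $\epsilon>0$.} Let $\tau=2\pi M^3\kappa^{-\alpha}$, so that $\omega_j=2\pi j/\tau$, and put
\[
c_j(\theta)=\frac1\tau\int_0^\tau e^{-i\omega_jt}\theta_{k_0}(t)\dd t .
\]
Below, $o(1)$ refers to $\kappa\to\infty$ with $M$ fixed, uniformly in $j$ and $t\le\tau$. In this limit $\tau\to0$, so we may assume that $\tau\le T$.

Let $F_\kappa$ be the conditional expectation of $1_U$ given the modes $|l|<\kappa$. Then $F_\kappa\to1_U$ in $L^4(\mu)$. The function $F_\kappa\theta_{k_0}$ is orthogonal to $G_1,G_2,\dots$, so
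\[
\int F_\kappa\theta_{k_0}\bar g\dd\mu=\int F_\kappa|\theta_{k_0}|^2\dd\mu=\mu(U).
\]
Let $(\theta,z)$ be the process of Lemma \ref{lem:proc} with $\omega=\omega_j$. From $\|g\|_2\le2$, Lemma \ref{lem:trunc} and \eqref{eq:corr} we get
\begin{equation}\label{eq:main}
\Big|\E\big[1_U(\theta(t))\theta_{k_0}(t)\bar z(t)\big]-\frac{\mu(U)}{16M}\Big|\le C'M^{-6}+o(1).
\end{equation}
For every white noise solution and every $F\in\mathcal C$, equation \eqref{eq:ode} and the chain rule give
\[
\big(\E|1_U(\theta(t))-1_U(\theta(0))|^2\big)^{1/2}\le2\|1_U-F\|_2+t\|\cL F\|_2 .
\]
As $\mathcal C$ is dense, we may replace $1_U(\theta(t))$ by $1_U(\theta(0))$ in \eqref{eq:main} with an error $o(1)$. By \eqref{eq:clock}, we may replace $z(t)$ by $e^{i\omega_jt}z(0)$ with an error $C'M^{-3}$. Averaging over $t\in[0,\tau]$, we find
\[
\Big|\E\big[1_U(\theta(0))\,c_j(\theta)\,\bar z(0)\big]-\frac{\mu(U)}{16M}\Big|\le C'M^{-3}+o(1).
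\]
So for every large $M$, and $\kappa$ large depending on $M$,
\[
\E\big[1_U(\theta(0))|c_j(\theta)|^2\big]\ge\Big(\frac{\mu(U)}{32M}\Big)^2\qquad(j=1,\dots,M^3),
\]
where for each $j$ the expectation refers to the solution with frequency $\omega_j$. Apply \eqref{eq:dom} to each of these solutions and sum over $j$. Bessel's inequality gives
\[
\frac{M\mu(U)^2}{1024}\le R\int\sum_j|c_j|^2\dd\bar P\le\frac R\tau\int_0^\tau\!\!\int|\theta_{k_0}(t)|^2\dd\bar P\dd t=R.
\]
This is false for large $M$. Hence $\mu(U)=0$.
\end{proof}

\end{document}
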